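\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Iso}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Reflectionless discrete Schr\"odinger operators]{Discrete Schr\"odinger operators reflectionless on several intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a union of $l$ disjoint compact intervals and let $\Iso(E)$ be the torus of reflectionless Jacobi matrices with spectrum $E$. We ask how many discrete Schr\"odinger operators $\Iso(E)$ can contain, whether they have to be periodic, and how small the gaps of an aperiodic operator can be. First we show that $l-1$ consecutive off-diagonal entries determine a matrix of $\Iso(E)$ up to at most $l!$ choices, and that this bound is sharp. It follows that every reflectionless discrete Schr\"odinger operator with finitely many gaps is periodic, with period at most $l!$. This was known for at most two gaps. Then we obtain a quantitative version for quasi-periodic operators. In particular, for a Diophantine frequency and every small non-constant analytic potential on $\T^d$, infinitely many gaps are longer than $\exp(-|k|^{d+2+\varepsilon})$, where $k$ is the label of the gap.
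\end{abstract}

\maketitle

\section{Introduction}

Let $l\in\N$, $g=l-1$, let $I_j=(e_j^-,e_j^+)$, $j=1,\ldots,g$, be intervals with disjoint closures contained in $(e^-,e^+)$, and put
\[
E=[e^-,e^+]\setminus\bigcup_{j=1}^g I_j,\qquad
R(z)=(z-e^-)(z-e^+)\prod_{j=1}^g(z-e_j^-)(z-e_j^+).
\]
Thus $E$ consists of $l$ intervals. The $I_j$ are called its gaps, and we write $I_0=\R\setminus[e^-,e^+]$. A Jacobi matrix is a bounded operator on $\ell^2(\Z)$ of the form
\[
(Ju)_n=a_nu_{n+1}+b_nu_n+a_{n-1}u_{n-1},\qquad a_n>0,\ b_n\in\R .
\]
If $a_n=1$ for all $n$, it is a discrete Schr\"odinger operator with potential $(b_n)$. We call $J$ reflectionless on $E$ if all diagonal entries of $(J-\xi-i0)^{-1}$ are purely imaginary for almost every $\xi\in E$. By $\Iso(E)$ we denote the set of Jacobi matrices which have spectrum $E$ and are reflectionless on $E$, with the topology of entrywise convergence.

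The description of $\Iso(E)$ goes back to the work of Akhiezer \cite{Akh} and Widom \cite{Wid} on orthogonal polynomials and to the theory of the Toda lattice, see \cite{DMN,Tes}. Sodin and Yuditskii \cite{SY} extended it to homogeneous sets with infinitely many gaps. The class is of interest because it contains the ergodic operators with spectrum $E$ whose Lyapunov exponent vanishes there \cite{Sim}, and because it attracts the recurrence coefficients of all measures with essential support $E$ and almost everywhere positive density \cite{Rem}.

It is well known that $\Iso(E)$ is a torus of dimension $g$. Its elements are periodic if the harmonic measures of the $l$ intervals are rational, and quasi-periodic without being periodic otherwise. In the same way, the operators $-d^2/dx^2+q$ with finitely many gaps include plenty of aperiodic ones. For discrete Schr\"odinger operators much less is known. If $l=1$ the potential is constant, cf.\ \cite{DS}. VandenBoom \cite{Van} proved that for $l\ge2$ there is no Schr\"odinger operator in $\Iso(E)$ if the harmonic measures are rationally independent, and that a reflectionless Schr\"odinger operator with at most two gaps is periodic. This leaves the question:
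\begin{quote}
Is every reflectionless discrete Schr\"odinger operator with finitely many gaps periodic?
\end{quote}
To our knowledge it has remained open for three or more gaps, and we answer it affirmatively. Reflectionlessness cannot be dropped, since there are quasi-periodic operators with positive Lyapunov exponent whose spectrum is an interval \cite{GSV}.

Two related questions are treated as well. The first is whether the number of open gaps of a periodic Schr\"odinger operator has to tend to infinity with the minimal period; small periods are studied in \cite{Van,ACF}. The second concerns small analytic quasi-periodic potentials with Diophantine frequency. Their gaps decay exponentially in the label \cite{LYZZ} and are open for generic potentials \cite{Eli,Pui}. Lower bounds for the lengths are known for special potentials, such as the cosine \cite{LYZZ}, but we know of none which holds for every non-constant potential.

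Our starting point is the idea by which Peherstorfer \cite{Peh} locates the zeros of orthogonal polynomials in the gaps. There the polynomial of degree $n$ is encoded by one point over each gap of the surface $y^2=R(z)$. These points solve a real Jacobi inversion problem whose data move linearly in $n$, with the harmonic measures as velocity. The problem is uniquely solvable because no two of the points lie above each other, and Kronecker's theorem then shows which positions occur. This decides the matter when the orbit is dense or finite. For the cases in between we follow the same linear motion on the complex Jacobi variety, where the same property of divisors limits the time which the orbit can spend on the theta divisor.

The paper is arranged as follows. In Section 2 we recall the representation of $\Iso(E)$ by theta functions and show that $(a_1^2,\ldots,a_g^2)$ extends to a finite holomorphic map whose degree depends on $l$ only. We also prepare the passage to infinitely many gaps. Section 3 contains the main results. The degree turns out to be $l!$ (Theorem \ref{count}), which gives periodicity and a bound for the period (Theorem \ref{periodic}). As a consequence, the off-diagonal recurrence coefficients of polynomials orthogonal on $E$ accumulate on a whole interval as soon as one harmonic measure is irrational (Theorem \ref{op}). Finally we let the genus tend to infinity and derive the lower bound for the gaps of quasi-periodic operators (Theorem \ref{gaps}).

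\section{Reflectionless Jacobi matrices and their representation in terms of theta functions}

In this section $g\ge1$. Let $h_j$ be the harmonic function on $\overline\C\setminus E$ with boundary value $1$ on the part of $E$ to the left of $I_j$ and $0$ on the rest of $E$. Put $\omega_j=h_j(\infty)$ and $\omega=(\omega_1,\ldots,\omega_g)$. The harmonic measures of the intervals of $E$ are all rational if and only if $\omega\in\mathbb Q^g$. With $\C_+$ the upper half-plane we set
\[
D(\varphi)=\int_{\C_+}|\nabla\varphi|^2,\qquad
T_{jk}=\int_{\C_+}\nabla h_j\cdot\nabla h_k,\qquad
|v|_E^2=v\cdot T^{-1}v\quad(v\in\R^g),
\]
and
\[
\theta(x)=\sum_{m\in\Z^g}\exp(-\pi m\cdot Tm+2\pi i\,m\cdot x),\qquad x\in\C^g .
\]
Let $\mathcal R$ be the Riemann surface $y^2=R(z)$, and take the loops over the gaps as the first half of a canonical homology basis. Then $X=\C^g/(\Z^g+iT\Z^g)$ is the Jacobi variety of $\mathcal R$ and $\theta$ is its theta function. We label the points over infinity so that the class of $\infty^+-\infty^-$ is $\omega$.

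For $J\in\Iso(E)$ let $\nu_+$ be $a_0^2$ times the spectral measure of the restriction of $J$ to $n\ge1$, and let $\nu_-$ be $a_{-1}^2$ times that of the restriction to $n\le-1$. Together with $b_0$ they determine $J$. There are points $\mu_j\in\overline{I_j}$ such that
\begin{equation}\label{F}
\begin{split}
F(z)&:=z-b_0+\int\frac{d(\nu_++\nu_-)(\xi)}{\xi-z}\\
&\phantom{:}=\sqrt{(z-e^-)(z-e^+)}\,\prod_j\frac{\sqrt{(z-e_j^-)(z-e_j^+)}}{z-\mu_j}.
\end{split}
\end{equation}
On $E$ both measures equal $|F(\xi+i0)|\,d\xi/2\pi$. The atom at a point $\mu_j\in I_j$ belongs entirely to one of them, and a sign $\varepsilon_j$ records to which. The pairs $(\mu_j,\varepsilon_j)$ are points of $\mathcal R$ and form the Dirichlet divisor of $J$. Up to an additive constant its image under the Abel map is
\begin{equation}\label{abel}
\A_j(J)=\frac12\sum_i\varepsilon_i\bigl(h_j(\mu_i)-h_j(e_i^-)\bigr)\mod 1 .
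\end{equation}
These facts and the next proposition are classical, see \cite[Chapters 8 and 9]{Tes}.

\begin{prop}\label{classical}
The map $\A$ is a homeomorphism of $\Iso(E)$ onto $\R^g/\Z^g$. With the appropriate convention for the signs, it turns the shift $(a_n,b_n)\mapsto(a_{n+1},b_{n+1})$ into the translation by $\omega$. There is $x_E\in\R^g$ such that the matrix $J(x)$ with $\A(J(x))+x_E=x$ has the entries
\begin{equation}\label{a}
a_n^2(x)=\cp(E)^2\,\frac{\theta(x+(n+1)\omega)\,\theta(x+(n-1)\omega)}{\theta(x+n\omega)^2},\qquad b_n(x)=b_0(x+n\omega).
\end{equation}
Here $b_0$ is meromorphic on $X$ and holomorphic where $\theta(x)\theta(x-\omega)\ne0$. For each $z>e^+$ there are $\eta\in\R^g$ and $p,q>0$ such that
\begin{equation}\label{b}
z-b_0(x)=p\,\frac{\theta(x+\eta+\omega)\,\theta(x-\omega)}{\theta(x+\eta)\,\theta(x)}
+q\,\frac{\theta(x+\eta-\omega)\,\theta(x)}{\theta(x+\eta)\,\theta(x-\omega)} .
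\end{equation}
\end{prop}

Relation \eqref{b} is the equation $(Ju)_0=zu_0$ for the Baker--Akhiezer solution
\[
u_n=e^{-nG(z)}\,\theta(x+\eta+n\omega)\big/\sqrt{\theta(x+n\omega)\,\theta(x+(n-1)\omega)},
\]
where $G$ is the Green's function of $\overline\C\setminus E$ with pole at infinity. The following estimates are standard. What matters for us is that they do not involve the genus.

\begin{lemma}\label{theta}
\begin{enumerate}
\item[a)] For $x,v\in\R^g$ we have $\theta(x)>0$ and $|\theta(x+iv)|\le e^{\pi|v|_E^2}\theta(x)$. The function $\log\theta(x)+\pi|x|_E^2$ is convex on $\R^g$.
\item[b)] Let $\varphi$ be continuous on $\overline{\C_+}\cup\{\infty\}$ with $D(\varphi)<\infty$. If $\varphi=0$ on $I_0$ and $\varphi=v_j$ on $I_j$, $j=1,\ldots,g$, then $|v|_E^2\le D(\varphi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Ad a). By Poisson summation
\[
\theta(x)=(\det T)^{-1/2}e^{-\pi x\cdot T^{-1}x}\sum_{m\in\Z^g}e^{-\pi|m|_E^2}\,e^{-2\pi m\cdot T^{-1}x}.
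\]
The sum is the Laplace transform of a positive measure, which gives all three claims.

Ad b). Let $u=T^{-1}v$ and $h=\sum u_jh_j$, so that $D(h)=u\cdot v=|v|_E^2$. The function $h$ is constant on each interval of $E$ and has the increment $-u_j$ over $I_j$. By Stokes' formula
\[
u\cdot v=\Bigl|\int_\R\varphi\,dh\Bigr|=\Bigl|\int_{\C_+}d\varphi\wedge dh\Bigr|\le D(\varphi)^{1/2}D(h)^{1/2}.\qedhere
\]
\end{proof}

Next we look at the orbit $x+n\omega$ for complex $x$. For the periodic Toda lattice the translates of the theta divisor were analysed in \cite{AvM}.

\begin{lemma}\label{run}
There is no $x\in\C^g$ with $\theta(x)=\theta(x+\omega)=\cdots=\theta(x+g\omega)=0$.
\end{lemma}

\begin{proof}
We use three facts, see \cite{Mum}. By Riemann's theorem there is a divisor class $\kappa$ of degree $g-1$ such that $\theta(x)=0$ if and only if $\kappa+x$ contains an effective divisor. If $P^*$ is the image of $P$ under the exchange of sheets, then $P+P^*$ is equivalent to $\infty^++\infty^-$. An effective divisor of degree $g$ which contains no pair $P+P^*$ is the only effective divisor in its class.

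Let $\theta(x)=0$. By the first two facts $\kappa+x$ contains a divisor $r\infty^++s\infty^-+Q$ with $r,s\ge0$, where $Q$ is effective, consists of finite points and contains no pair $P+P^*$. Note that $s\le g-1$. The class $\kappa+x+(s+1)\omega$ contains $Q'-\infty^-$, where
\[
Q'=(r+s+1)\infty^++Q .
\]
By the third fact $Q'$ is the only effective divisor in its class. It does not contain $\infty^-$, so $Q'-\infty^-$ is not equivalent to an effective divisor. Hence $\theta(x+(s+1)\omega)\ne0$.
\end{proof}

\begin{notation}
Put $\C^*=\C\setminus\{0\}$ and
\[
U=\{x\in X:\theta(x+n\omega)\ne0\text{ for }n=0,\ldots,l\}.
\]
This set is open and connected and contains $\R^g/\Z^g$. By \eqref{a},
\[
\Phi=(a_1^2,\ldots,a_g^2):U\to(\C^*)^g
\]
is a holomorphic map.
\end{notation}

\begin{lemma}\label{degree}
The map $\Phi$ is proper and has finite fibres. The number of points in a fibre, counted with multiplicities, depends neither on the fibre nor on $E$, but only on $l$.
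\end{lemma}

\begin{proof}
The function $\|\theta\|(x)=|\theta(x)|e^{-\pi|\im x|_E^2}$ is continuous on the compact torus $X$. For $x\in U$ put $s_n=\log\|\theta\|(x+n\omega)$, $n=0,\ldots,l$. By compactness and Lemma \ref{run} there is a constant $C$ such that
\begin{equation}\label{s}
s_n\le C,\qquad \max_{0\le n\le g}s_n\ge-C,\qquad\max_{1\le n\le l}s_n\ge-C .
\end{equation}
Since $\omega$ is real, \eqref{a} gives
\[
s_{n+1}-2s_n+s_{n-1}=\log|a_n^2(x)|-2\log\cp(E),\qquad n=1,\ldots,g .
\]
Let $\Phi(x)$ stay in a compact subset of $(\C^*)^g$. Then $s_n$ differs by a bounded amount from $((l-n)s_0+ns_l)/l$. If $s_0\le s_l$, the second inequality in \eqref{s} bounds $s_0+gs_l$ from below, and then the first one bounds $s_0$ from below. If $s_l\le s_0$ we use the third inequality in the same way. In both cases all $s_n$ are bounded from below, so $x$ stays in a compact subset of $U$. Thus $\Phi$ is proper.

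A fibre of $\Phi$ is therefore a compact analytic subset of $U$. The function $-\log\|\theta\|$ is strictly plurisubharmonic on $U$, so by the maximum principle the fibre has no component of positive dimension. Hence it is finite. Its points have positive multiplicities, and their sum is the topological degree of the proper map $\Phi$.

Finally number the gaps from left to right and move the endpoints of $E$ along a path. Then $T$, $\omega$ and $\cp(E)$ vary continuously. Identify all the tori $X$ with $\R^{2g}/\Z^{2g}$ by $x=x'+iTx''$. The constant in \eqref{s} can be chosen uniformly along the path, so the maps $\Phi$ form a proper homotopy and the degree does not change. Any two systems of $l$ intervals can be joined by such a path.
\end{proof}

For the last theorem of the paper we need sets with infinitely many gaps. A compact set $\Sigma=[e^-,e^+]\setminus\bigcup_{j\ge1}I_j$ is called homogeneous if $|\Sigma\cap(\xi-r,\xi+r)|\ge cr$ for some $c>0$, all $\xi\in\Sigma$ and all small $r>0$. We define $G$, $h_j$, $\omega_j$ and $\Iso(\Sigma)$ as before and put $\T=\R/\Z$. The following is due to Sodin and Yuditskii \cite{SY}.

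\begin{prop}\label{SY}
Let $\Sigma$ be homogeneous. Then $\Sigma$ is regular for the Dirichlet problem and $\sum_j\max_{I_j}G<\infty$. Formula \eqref{F} and the description of $\nu_\pm$ after it hold for every $J\in\Iso(\Sigma)$, and every divisor with one point over each closed gap belongs to exactly one $J$. The map \eqref{abel} is a homeomorphism of $\Iso(\Sigma)$ onto $\T^\N$ which turns the shift into the translation by $\omega$. If $J[\chi]$ denotes the matrix with $\A(J[\chi])=\chi$, then
\begin{equation}\label{K}
a_n[\chi]=\cp(\Sigma)\,\frac{K(\chi+(n+1)\omega)}{K(\chi+n\omega)}
\end{equation}
with a positive continuous function $K$ on $\T^\N$.
\end{prop}

Approximation by finitely many gaps also belongs to that theory. We include a proof of the form we need. Put $\Sigma_g=[e^-,e^+]\setminus\bigcup_{j\le g}I_j$, and mark the objects which belong to $\Sigma_g$ by an index $g$.

\begin{lemma}\label{approx}
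Let $\Sigma$ be homogeneous and $J_g\in\Iso(\Sigma_g)$. If $\A^{(g)}(J_g)\to\chi$ coordinatewise along a sequence $g\to\infty$, then $J_g\to J[\chi]$ entrywise along this sequence.
\end{lemma}

\begin{proof}
By compactness we may assume that the divisors of $J_g$ converge, gap by gap, to the divisor of some $J\in\Iso(\Sigma)$. We show that $\A(J)=\chi$ and $J_g\to J$.

Fix $j$ and let $g\ge j$. On the vertical line through the midpoint of $I_j$ we have $G_g\ge G_j\ge1/C_j$ for some $C_j>0$. The maximum principle in the two half-planes gives
\[
|h_j^{(g)}(\xi)-h_j^{(g)}(e_i^-)|\le C_jG_g(\xi)\le C_jG(\xi),\qquad \xi\in I_i,\ i\ne j,\ 1\le i\le g,
\]
and the same bound for $h_j$ on all gaps other than $I_j$. In particular $|h_j^{(g)}-h_j|\le C_j\sup_{i>g}\max_{I_i}G$ on $\Sigma_g$, and hence everywhere. So $h_j^{(g)}\to h_j$ uniformly, and dominated convergence in \eqref{abel} yields $\A_j(J)=\chi_j$.

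The logarithm of the $i$-th factor of the product in \eqref{F} is the Cauchy transform of a function which is supported on $I_i$, has modulus $1/2$ and changes its sign at $\mu_i$. Thus $\log(F_g/F)$ is the Cauchy transform of a function on $[e^-,e^+]$ which tends to $0$ in $L^2$. It follows that the entries $b_0$ converge, that $\nu^{(g)}_++\nu^{(g)}_-\to\nu_++\nu_-$ weakly, and that $|F_g|\to|F|$ in measure on $\Sigma$. If $\mu_i\in I_i$, the corresponding atoms converge too, and their signs are eventually $\varepsilon_i$. By Fatou's lemma, all weak limit points of $\nu_\pm^{(g)}$ are at least $\nu_\pm$. Since the sums converge to $\nu_++\nu_-$, we get $\nu_\pm^{(g)}\to\nu_\pm$, and so $J_g\to J$.
\end{proof}

\section{Main results}

By a theorem of Friedland \cite{Fri}, the off-diagonal part and the eigenvalues of an $l\times l$ matrix determine its diagonal up to at most $l!$ choices; see \cite{Kap} for periodic potentials. Lemma \ref{degree} allows us to carry this count over from periodic matrices to every system of $l$ intervals.

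\begin{thm}\label{count}
\begin{enumerate}
\item[a)] Let $E$ consist of $l$ intervals and let $c_1,\ldots,c_{l-1}>0$. Then at most $l!$ matrices $J\in\Iso(E)$ satisfy $a_n=c_n$ for $n=1,\ldots,l-1$.
\item[b)] For every $l$ there is a set $E$ of $l$ intervals such that $\Iso(E)$ contains $l!$ discrete Schr\"odinger operators.
\end{enumerate}
\end{thm}

\begin{proof}
For $l=1$ the set $\Iso(E)$ is a single point, which is a Schr\"odinger operator if $E=[-2,2]$. So let $l\ge2$. For $l$-periodic sequences $(a_n^2)$, $(b_n)$ put
\[
\mathcal M(z)=\begin{pmatrix}z-b_l&-a_{l-1}^2\\1&0\end{pmatrix}\cdots\begin{pmatrix}z-b_1&-a_0^2\\1&0\end{pmatrix}.
\]
For $m=1,\ldots,l$ the coefficient of $z^{l-m}$ in $\operatorname{tr}\mathcal M$ is
\begin{equation}\label{sym}
(-1)^m\sigma_m(b_1,\ldots,b_l)+\text{terms of degree at most $m-2$ in }b_1,\ldots,b_l,
\end{equation}
where $\sigma_m$ is the elementary symmetric polynomial of degree $m$.

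Ad b). Let $\Delta=\operatorname{tr}\mathcal M$ for $a_n=1$ and $b_n=\lambda n$, $n=1,\ldots,l$. For large $\lambda$ the spectrum $E^\circ=\Delta^{-1}([-2,2])$ of this periodic operator consists of $l$ disjoint intervals. Consider the equation $\operatorname{tr}\mathcal M=\Delta$ for $a_n=1$ and $b_n=\lambda\beta_n$. By \eqref{sym} it has the form
\[
\sigma_m(\beta)=\sigma_m(1,\ldots,l)+O(\lambda^{-2}),\qquad m=1,\ldots,l .
\]
At $1/\lambda=0$ the permutations of $(1,\ldots,l)$ are non-degenerate solutions. By the implicit function theorem there are $l!$ different real solutions for large $\lambda$. The corresponding periodic operators have spectrum $E^\circ$ and are reflectionless on it.

Ad a). The matrices in question correspond to points of one fibre of $\Phi$. By Lemma \ref{degree} it suffices to show that the degree of $\Phi$ is at most $l!$ for $E=E^\circ$. Here $\cp(E)=1$, $R=\Delta^2-4$ and $l\omega\in\Z^g$. By \eqref{a}, all $a_n^2$ and $b_n$ are holomorphic on $U$ and $l$-periodic in $n$, and $a_1^2\cdots a_l^2=1$. For real $x$ the matrix $J(x)$ has spectrum $E$, so $\operatorname{tr}\mathcal M=\Delta$. By analytic continuation this holds on $U$. Hence the value $\Phi(x)$ fixes all $a_n^2(x)$ and imposes $l$ equations on $b_1(x),\ldots,b_l(x)$. By \eqref{sym} their leading forms are $\pm\sigma_1,\ldots,\pm\sigma_l$, which have no common zero except the origin. By B\'ezout's theorem there are at most $l!$ solutions.

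It remains to recover $x$ from the entries. The entry $\mathcal M_{21}$ is a monic polynomial of degree $g$, and $(\mathcal M_{11}-\mathcal M_{22})^2=R$ at its zeros $\mu_j$. For real $x$ the points
\[
\bigl(\mu_j,(\mathcal M_{11}-\mathcal M_{22})(\mu_j)\bigr)\in\mathcal R,\qquad j=1,\ldots,g,
\]
form the Dirichlet divisor of $J(x)$, up to a fixed choice of sheets. So their Abel image is $\pm x$ plus a constant. This identity extends analytically to the set $U'\subset U$ where the $\mu_j$ are distinct, which is the complement of a proper analytic subset and thus connected. Therefore $x\in U'$ is determined by the entries. A regular value of $\Phi$ outside the null set $\Phi(U\setminus U')$ now has at most $l!$ preimages, which proves the claim.
\end{proof}

We can now answer the question from the introduction.

\begin{thm}\label{periodic}
Let $H$ be a discrete Schr\"odinger operator whose spectrum $E$ consists of $l$ intervals, and let $H$ be reflectionless on $E$. Then $H$ is periodic. Its minimal period $N$ satisfies $N\le l!$, and the harmonic measures of the intervals are multiples of $1/N$.
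\end{thm}

\begin{proof}
All shifts of $H$ lie in $\Iso(E)$ and have $a_1=\cdots=a_{l-1}=1$. By Theorem \ref{count} at most $l!$ of them are different. So $H$ is periodic with $N\le l!$, and $N\omega\in\Z^g$ by Proposition \ref{classical}.
\end{proof}

\begin{cor}\label{ergodic}
\begin{enumerate}
\item[a)] If a discrete Schr\"odinger operator has minimal period $N$ and $g$ open gaps, then $(g+1)!\ge N$. In particular $g\ge(1+o(1))\log N/\log\log N$ as $N\to\infty$.
\item[b)] Let the Lyapunov exponent of a bounded ergodic family of discrete Schr\"odinger operators vanish almost everywhere on the almost sure spectrum $\Sigma$. Then either the potentials are almost surely periodic or $\Sigma$ has infinitely many gaps.
\end{enumerate}
\end{cor}

\begin{proof}
Ad a). A periodic operator is reflectionless on its spectrum.

Ad b). The set $\Sigma$ has no isolated points. If it has finitely many gaps, it is therefore a finite union of intervals. By Kotani's theorem \cite{Sim}, almost every operator of the family is reflectionless on the set where the Lyapunov exponent vanishes. So Theorem \ref{periodic} applies.
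\end{proof}

For orthogonal polynomials we obtain a counterpart, for the recurrence coefficients, of the results of \cite{Peh} on the accumulation points of zeros.

\begin{thm}\label{op}
Let $\mu$ be a compactly supported probability measure on $\R$ whose essential support is a finite union $E$ of intervals, and let $\mu'>0$ almost everywhere on $E$. Let $a_n,b_n$, $n\ge1$, be the recurrence coefficients of its orthonormal polynomials.
\begin{enumerate}
\item[a)] If the harmonic measure of at least one interval of $E$ is irrational, then the set of accumulation points of $(a_n)$ contains an interval.
\item[b)] If $(a_n)$ has finitely many accumulation points, then there is a periodic $\tilde J\in\Iso(E)$ with $a_n-\tilde a_n\to0$ and $b_n-\tilde b_n\to0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\Omega$ be the set of entrywise limit points of the shifted sequences $(a_{n+m},b_{n+m})_n$ as $m\to\infty$. It is non-empty, compact and shift invariant. By Remling's theorem \cite{Rem} we have $\Omega\subset\Iso(E)$.

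Ad a). Since $\omega\notin\mathbb Q^g$, Kronecker's theorem shows that $\A(\Omega)$ contains a translate of a subtorus of positive dimension. By Theorem \ref{count} one of the continuous functions $a_1,\ldots,a_g$ is non-constant on this connected set. Each of its values there is an accumulation point of $(a_n)$.

Ad b). By Theorem \ref{count} the set $\Omega$ is finite, so its elements are periodic. For large $m$ the $m$-th shifted sequence is close to exactly one $J_m\in\Omega$. Since the shift is continuous, $J_{m+1}$ is the shift of $J_m$ for all large $m$, which is the assertion.
\end{proof}

We turn to a quantitative form of Corollary \ref{ergodic}b). With infinitely many gaps there is no compact Jacobi variety, and the next lemma takes over the role of compactness. It is a periodic version, in several variables, of the difference analogue of the lemma on the logarithmic derivative \cite{CF,HK}.

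\begin{lemma}\label{entire}
Let $\Psi\not\equiv0$ be entire on $\C^d$ and $\Z^d$-periodic, and suppose that $\log|\Psi(t+is)|\le C(1+|s|^2)$ for $t,s\in\R^d$. Let $\alpha\in\R^d$ and $p,q\in\C$. If
\[
W=\frac{p\,\Psi(\cdot+\alpha)+q\,\Psi(\cdot-\alpha)}{\Psi}
\]
is entire, then $W$ is constant.
\end{lemma}

\begin{proof}
The function $u(t,s)=\log|\Psi(t+is)|$ on $\T^d\times\R^d$ is plurisubharmonic, so its mean $\bar u(s)$ over $t$ is convex. Together with the upper bound for $u$ this shows that $|\bar u(s)|$ and $\int|u(t,s)|\,dt$ are $O(1+|s|^2)$. Put $Z_r=\T^d\times\{|s|\le r\}$, $r\ge1$. The positive measures $\Delta u$ and $\Delta\bar u$, where $\Delta$ now denotes the Laplacian, give the same mass to $Z_r$. Testing with a cut-off function in $s$ at scale $r$ shows that this mass is $O(r^d)$. Hence $w=u-\bar u$ satisfies $|\Delta w|(Z_r)=O(r^d)$.

Let $P_\tau$ and $Q_\tau$ be the heat kernels of $\T^d$ and $\R^d$, and put
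\[
\Gamma(t,s)=\int_0^\infty(P_\tau(t)-1)\,Q_\tau(s)\,d\tau .
\]
Since $\|P_\tau-1\|_{L^1}$ decays exponentially, $|\Gamma|$ has finite moments of all orders. The function $w$ is tempered and has mean zero in $t$, so a comparison of Fourier transforms gives $w=-\Gamma*\Delta w$. Thus
\[
\int_{Z_r}|w|\le C\iint|\Gamma(t,s)|\,(r+|s|)^d\,dt\,ds=O(r^d).
\]
Because $\alpha$ is real,
\[
\log^+|W(t+is)|\le C+|w(t+\alpha,s)|+|w(t-\alpha,s)|+|w(t,s)| .
\]
So the periodic subharmonic function $\log^+|W|$ has bounded means over the balls of radius $r\ge1$ about the origin of $\C^d$. Applying the mean value inequality at any point and letting $r\to\infty$, we see that it is bounded. Liouville's theorem finishes the proof.
\end{proof}

\begin{notation}
Let $\alpha\in\R^d$ be Diophantine, that is, $\dist(k\cdot\alpha,\Z)\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all $k\in\Z^d\setminus\{0\}$. For a continuous function $V:\T^d\to\R$ let $H_t$ be the Schr\"odinger operator with potential $V(t+n\alpha)$. Its spectrum $\Sigma$ does not depend on $t$. Let $I_j$ be the gaps of $\Sigma$ and $\gamma_j>0$ their lengths. By the gap labelling theorem \cite{DeSo}, the integrated density of states on $I_j$ equals $k_j\cdot\alpha$ modulo $1$, with distinct labels $k_j\in\Z^d\setminus\{0\}$.
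\end{notation}

\begin{thm}\label{gaps}
Let $V$ be non-constant. Suppose that the Lyapunov exponent vanishes on $\Sigma$ and that the integrated density of states is H\"older continuous. Then
\begin{equation}\label{sum}
\sum_j\frac{|k_j|^2}{\log(1+1/\gamma_j)}=\infty .
\end{equation}
\end{thm}

\begin{proof}
By Corollary \ref{ergodic}b) there are infinitely many gaps. We number them so that $|k_j|$ is non-decreasing, and we put $k_0=0$. By the Thouless formula the Lyapunov exponent is the Green's function $G$ of $\overline\C\setminus\Sigma$, $\cp(\Sigma)=1$, and the density of states is the equilibrium measure $\rho$ of $\Sigma$. Hence $\omega_j=k_j\cdot\alpha$ modulo $1$. The Diophantine condition and the H\"older continuity give constants $c,\beta>0$ with
\begin{equation}\label{sep}
\dist(I_i,I_j)\ge c|k_j|^{-\beta}\qquad\text{for }0\le i<j .
\end{equation}
Assume that the series \eqref{sum} converges. Then $\gamma_j\le e^{-|k_j|^2}$ for large $j$. We shall deduce that $V$ is constant.

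\emph{Step 1. The operators $H_t$ in terms of the Abel map.} First, $\Sigma$ is homogeneous, by an argument as in \cite{DGL,LYZZ}. Let $\xi\in\Sigma$ and let $r$ be small. By \eqref{sep}, all but one of the sets $I_j$, $j\ge0$, which meet $(\xi-r,\xi+r)$ have $|k_j|\ge(c/2r)^{1/\beta}$, so their total length is less than $r/2$. The remaining one lies on one side of $\xi$ within this interval. Thus $|\Sigma\cap(\xi-r,\xi+r)|\ge r/2$.

By Kotani's theorem, after translating $V$ we may assume that $H_0=J[\chi_0]\in\Iso(\Sigma)$. Put
\[
Mt=(k_j\cdot t)_{j\ge1},\qquad M_gt=(k_1\cdot t,\ldots,k_g\cdot t).
\]
Then $M\alpha=\omega$ in $\T^\N$, and
\begin{equation}\label{hull}
J[\chi_0+Mt]=H_t\qquad\text{for all }t\in\T^d,
\end{equation}
since this holds for $t=n\alpha$ and both sides are continuous in $t$.

\emph{Step 2. Two estimates.} Write $|\cdot|_g$ for $|\cdot|_{\Sigma_g}$ and put $\delta_g=\omega^{(g)}-(\omega_1,\ldots,\omega_g)$. Then $\omega^{(g)}=M_g\alpha+\delta_g$ modulo $\Z^g$. We claim that
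\begin{equation}\label{energy}
|M_gt|_g^2\le\Lambda|t|^2\quad(t\in\R^d)\qquad\text{and}\qquad|\delta_g|_g\to0,
\end{equation}
with $\Lambda$ independent of $g$.

Let $|t|=1$ and $v_j=k_j\cdot t$. Choose $j_0$ so that for $j>j_0$ we have $\gamma_j<1/2$ and the disc of radius $\sqrt{\gamma_j}$ about the midpoint $\xi_j$ of $I_j$ misses $I_0,\ldots,I_{j-1}$. This is possible by \eqref{sep}. Take a compactly supported Lipschitz function $\varphi_{j_0}$ which equals $v_j$ on $I_j$ for $0\le j\le j_0$, with $|\varphi_{j_0}|\le|k_{j_0}|$ and with $D(\varphi_{j_0})$ bounded uniformly in $t$. For $j>j_0$ let $\zeta_j(z)$ be $0$ for $|z-\xi_j|\le\gamma_j$, $1$ for $|z-\xi_j|\ge\sqrt{\gamma_j}$, and linear in $\log|z-\xi_j|$ in between. Then $D(\zeta_j)=2\pi/\log(1/\gamma_j)$. Define
\[
\varphi_j=\min\bigl\{\max\{\varphi_{j-1},\,v_j-2|k_j|\zeta_j\},\ v_j+2|k_j|\zeta_j\bigr\}.
\]
The values of $\varphi_j$ lie between those of $\varphi_{j-1}$ and $v_j$, so $|\varphi_j|\le|k_j|$ by induction. Further, $\varphi_j=\varphi_{j-1}$ where $\zeta_j=1$, and $\varphi_j=v_j$ on $I_j$. Thus $\varphi_j=v_i$ on $I_i$ for all $i\le j$. Almost everywhere $\nabla\varphi_j$ equals $\nabla\varphi_{j-1}$ or $\pm2|k_j|\nabla\zeta_j$, and therefore
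\[
D(\varphi_j)\le D(\varphi_{j-1})+\frac{8\pi|k_j|^2}{\log(1/\gamma_j)} .
\]
By our assumption $D(\varphi_j)$ is bounded, and Lemma \ref{theta}b) gives the first estimate.

For the second let $\rho_g$ be the equilibrium measure of $\Sigma_g$ and
\[
\varphi(z)=\frac1\pi\int\arg(z-\xi)\,d(\rho-\rho_g)(\xi).
\]
This function vanishes on $I_0$ and equals $\omega_j^{(g)}-\omega_j$ on $I_j$, $j\le g$. The number $\pi D(\varphi)$ is the logarithmic energy of $\rho-\rho_g$. As the potential of $\rho_g$ is constant on $\Sigma_g\supset\Sigma$, this energy is $\log(\cp(\Sigma_g)/\cp(\Sigma))$, which tends to $0$. Lemma \ref{theta}b) applies again.

\emph{Step 3. Limits of theta functions.} Let $x_g\in\R^g$ be arbitrary. For $n\in\Z$ and $t\in\C^d$ put
\[
f_{g,n}(t)=e^{-m_{g,n}}\,\theta_g(x_g+M_gt+n\delta_g),
\]
where $m_{g,n}\in\R$ is chosen so that $\log f_{g,n}$ has mean zero on $\T^d$. These functions are entire and $\Z^d$-periodic, and
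\begin{equation}\label{shift}
\theta_g(x_g+M_gt+n\omega^{(g)})=e^{m_{g,n}}f_{g,n}(t+n\alpha).
\end{equation}
By Lemma \ref{theta}a) and \eqref{energy} the Hessian of $\log f_{g,n}$ on $\R^d$ is at least $-2\pi\Lambda$. Expanding at a point of maximum, we see that the oscillation of $\log f_{g,n}$ on $\T^d$ is bounded independently of $g$ and $n$. With Lemma \ref{theta}a) again,
\begin{equation}\label{normal}
C^{-1}\le f_{g,n}(t)\le C,\qquad|f_{g,n}(t+is)|\le Ce^{\pi\Lambda|s|^2}\qquad(t,s\in\R^d).
\end{equation}
Pass to a subsequence along which $f_{g,n}\to f_n$ locally uniformly on $\C^d$ for every $n$, and $x_g-x_{\Sigma_g}\to\chi$ coordinatewise modulo $1$. We claim that $f_n$ does not depend on $n$.

Put $\ell_{g,n}=m_{g,n+1}-2m_{g,n}+m_{g,n-1}$. By \eqref{a}, \eqref{shift} and Lemma \ref{approx}, the numbers $\ell_{g,n}$ converge to some $\ell_n$, and for real $t$
\begin{equation}\label{alimit}
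a_n[\chi+Mt]^2=e^{\ell_n}\,\frac{f_{n+1}(t+(n+1)\alpha)\,f_{n-1}(t+(n-1)\alpha)}{f_n(t+n\alpha)^2}.
\end{equation}
By \eqref{K} and $M\alpha=\omega$, the logarithm of the left hand side has mean zero on $\T^d$. Hence $\ell_n=0$. On the other hand the convexity in Lemma \ref{theta}a) gives, for real $t$,
\[
\log f_{g,n+1}(t)-2\log f_{g,n}(t)+\log f_{g,n-1}(t)\ge-\ell_{g,n}-2\pi|\delta_g|_g^2 .
\]
The right hand side tends to $0$. So $n\mapsto\log f_n(t)$ is convex and bounded on $\Z$, and thus constant, as claimed.

\emph{Step 4. Conclusion.} Choose $x_g$ so that $x_g-x_{\Sigma_g}$ consists of the first $g$ coordinates of $\chi_0$. Denote the functions of Step 3 for this sequence by $\Theta_{g,n}$ and their common limit by $\Theta$. Since the matrices \eqref{hull} are Schr\"odinger operators, \eqref{alimit} becomes
\[
\Theta(t+\alpha)\,\Theta(t-\alpha)=\Theta(t)^2 .
\]
Comparing the Fourier coefficients of the logarithms, and recalling that $\log\Theta$ has mean zero, we get $\Theta\equiv1$.

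Fix $z>e^+$ and let $\eta_g$ be the vector in \eqref{b} for $\Sigma_g$. Passing to a further subsequence, apply Step 3 to $x_g+\eta_g$, and denote the functions by $\Psi_{g,n}$ and their common limit by $\Psi$. Put $V_g(t)=b_0^{(g)}(x_g+M_gt)$. By \eqref{b} and \eqref{shift} there are $p_g,q_g>0$ with
\begin{multline*}
(z-V_g(t))\,\Psi_{g,0}(t)=p_g\,\Psi_{g,1}(t+\alpha)\,\frac{\Theta_{g,-1}(t-\alpha)}{\Theta_{g,0}(t)}\\
+q_g\,\Psi_{g,-1}(t-\alpha)\,\frac{\Theta_{g,0}(t)}{\Theta_{g,-1}(t-\alpha)} .
\end{multline*}
Taking $t=0$ and using \eqref{normal}, we see that $p_g$ and $q_g$ are bounded. So we may assume that $p_g\to p$ and $q_g\to q$.

The function $V_g$ is holomorphic where $\Theta_{g,0}(t)\Theta_{g,-1}(t-\alpha)\ne0$. Since $\Theta\equiv1$, it is holomorphic on any given ball of $\C^d$ once $g$ is large. By the last formula $V_g$ converges locally uniformly outside the zero set of $\Psi$. By the maximum principle on small circles which avoid this set, it converges locally uniformly on all of $\C^d$. On $\R^d$ the limit is $V$, by Lemma \ref{approx} and \eqref{hull}. Thus $V$ extends to an entire function, and
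\[
(z-V(t))\,\Psi(t)=p\,\Psi(t+\alpha)+q\,\Psi(t-\alpha).
\]
By \eqref{normal} and Lemma \ref{entire} the function $V$ is constant, which is the desired contradiction.
\end{proof}

For Diophantine $\alpha$ both assumptions of Theorem \ref{gaps} hold if $V$ is analytic in a strip and its supremum there is below a threshold which depends only on $\alpha$ and the strip, see \cite{Eli,Had}. Since $\sum_{k\ne0}|k|^{-d-\varepsilon}$ converges, we obtain the following.

\begin{cor}
Let $\alpha\in\R^d$ be Diophantine and $r>0$. There is $\lambda_0>0$ with the following property. If $V:\T^d\to\R$ is non-constant and extends analytically to $|\im t|<r$ with $|V|<\lambda_0$, then for every $\varepsilon>0$ infinitely many gaps of $H_t$ satisfy
\[
\gamma_j>\exp\bigl(-|k_j|^{d+2+\varepsilon}\bigr).
\]
\end{cor}

For $l\le3$, and for rationally independent harmonic measures, Theorem \ref{periodic} gives back the finite gap results of \cite{Van} quoted in the introduction. The number $l!$ is the exact maximal number of Schr\"odinger operators in $\Iso(E)$. We do not claim that it is the best bound for the period, nor that the exponent $d+2$ in the last corollary is optimal.

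\end{document}
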